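\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\G{\Gamma}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\C{\mathcal C}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\T{\mathcal T}
\def\wh{\widehat}
\def\Isom{{\rm Isom}}
\def\Sc{{\rm Sc}}
\def\ov{{\rm ov}}
\def\lab{{\rm lab}}

\begin{document}

\title{Uniform arithmetic hyperbolic lattices in high dimensions are not determined by their finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\G$ be a uniform arithmetic lattice in the isometry group of real hyperbolic $n$-space, where $n\ge 6$, and assume that $\G$ is not trialitarian if $n=7$. We prove that infinitely many pairwise non-isomorphic, finitely generated, residually finite groups have the same finite quotients as $\G$. They are subgroups of $\G$, and their inclusions induce isomorphisms of profinite completions. Thus none of these lattices is profinitely rigid or Grothendieck rigid. The subgroups are assembled from the fibres of totally geodesic $3$-manifolds. Their finite generation comes from a reversible counter machine that draws a copy of a graph in which the machine itself is contained.
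\end{abstract}

\section{Introduction}

Write $\C(\G)$ for the set of finite quotients of a finitely generated group $\G$, taken up to isomorphism. Knowing $\C(\G)$ is equivalent to knowing the profinite completion $\wh\G$. A finitely generated, residually finite group is \emph{profinitely rigid} if no other such group has the same finite quotients.

Bridson, Conder and Reid \cite{BCR} proved that $\C(\G)$ distinguishes a Fuchsian group from all other lattices in connected Lie groups, and suggested that lattices in ${\rm PSL}(2,\mathbb C)$ should behave similarly. Later work has borne this out. Bridson, McReynolds, Reid and Spitler \cite{BMRS1,BMRS2} found profinitely rigid arithmetic lattices in dimensions $2$ and $3$. Liu \cite{Liu} showed that finite quotients determine a hyperbolic $3$-manifold of finite volume up to finitely many possibilities, and Xu \cite{Xu} has shown that they distinguish all lattices in ${\rm PSL}(2,\mathbb C)$ from one another.

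One would like to know whether this rigidity is a feature of real hyperbolic geometry or only of low dimensions. We show that, for closed arithmetic manifolds and orbifolds of high dimension, profinite rigidity fails in every case.

\begin{theorem}\label{main}
Let $n\geq 6$ and let $\G<\Isom(\HH^n)$ be a uniform arithmetic lattice, not of trialitarian type if $n=7$. Then there are infinitely many pairwise non-isomorphic, finitely generated, residually finite groups $\Lambda$ with $\C(\Lambda)=\C(\G)$.
\end{theorem}

Trialitarian lattices exist only in dimension $7$, so the theorem covers all uniform arithmetic lattices for $n=6$ and $n\ge 8$. No passage to a subgroup of finite index is needed. We deduce it from a more precise statement.

\begin{theorem}\label{pair}
Let $\G$ be as in Theorem~\ref{main} and let $L>0$. There is a finitely generated subgroup $\Lambda<\G$ such that
\begin{enumerate}
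\item[{\rm (a)}] the inclusion induces an isomorphism $\wh\Lambda\to\wh\G$, and
\item[{\rm (b)}] every non-trivial element of $\Lambda$ moves every point of $\HH^n$ by more than $L$.
\end{enumerate}
\end{theorem}

For large $L$ the subgroup $\Lambda$ is proper, so $\Lambda\hookrightarrow\G$ is a \emph{Grothendieck pair}. Jaikin-Zapirain and Lubotzky \cite[Questions 1(c)]{JL} asked whether lattices in ${\rm SO}(n,1)$, $n\geq4$, are right Grothendieck rigid, that is, whether they contain no such subgroups. The answer is negative for all of the lattices above.

Lattices with the same finite quotients are known in ${\rm PU}(n,1)$ \cite{St} and in higher rank \cite{Aka}. They come in finite families, produced by Galois conjugation or by the congruence subgroup property. The classical Grothendieck pairs \cite{PT,BL,BG} come from finitely generated normal subgroups, or from fibre products, over a group with no finite quotients. Our construction uses none of these mechanisms.

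We describe $\Lambda$ as the group of labels of loops in an infinite graph labelled by elements of $\G$. The basic building block is the infinite cyclic cover of a fibred, totally geodesic $3$-manifold. Its group is finitely generated, so any homomorphism to a finite group is \emph{periodic} along it. Using this, we enlarge any graph $X$ with finitely generated group to a graph $E(X)$ with the following property: a homomorphism from the group of $X$ to a finite group that extends over $E(X)$ also extends to $\G$.

The group of $E(X)$ comes with infinitely many new generators, to which the same treatment would have to be applied in turn. To end this regress we arrange that the new generators are redundant. We take five graphs $X_i$ which simulate counter machines and which, once glued together at a point, draw a copy of the graphs $E(X_i)$. Finally, a general position argument shows that the resulting group is not all of $\G$. This is where we need $n\ge6$: two generic $2$-spheres in $S^{n-1}$ are then disjoint.

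Several ideas come from elsewhere. Sun \cite{Sun} glued fibres of totally geodesic $3$-manifolds along closed geodesics to obtain non-separable subgroups of these lattices. The coding of counter machines by maps between arithmetic progressions goes back to Minsky and Conway \cite{Co}, and Kazachkov \cite{Ka} has recently applied it to the membership problem for right-angled Artin groups. Reversible computation is due to Bennett \cite{Be} and, for counter machines, to Morita \cite{Mo}. The use we make of it is modelled on Higman's embedding theorem and Kleene's recursion theorem.

Section 2 introduces the building blocks, and Section 3 shows how to put them in general position. In Section 4 we construct $E(X)$, and in Section 5 the machines. The theorems are proved in Section 6.

\section{Fibres and scaffolds}

From now on $\G$ is as in Theorem~\ref{main}. We use the hyperboloid model $\HH^n\subset\R^{n,1}$, with metric $d$ and Gromov products $(x|y)_w$. Fix $\delta$ such that $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$ for all points.

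\subsection{Rational subspaces}

For a totally geodesic subspace $\Pi$, let $V_\Pi$ be its linear span and let $\G_\Pi$ be the subgroup of $\G$ acting trivially on $V_\Pi^\perp$. Call $\Pi$ \emph{rational} if $\G_\Pi$ acts cocompactly on it. Two lines $\ell,\ell'$ are \emph{skew} if $\dim(V_\ell+V_{\ell'})=4$; they then span a $3$-plane.

\begin{lemma}\label{rational}
Rational lines are dense in the space of lines. Two skew rational lines span a rational $3$-plane. If $\Pi,\Pi'$ are rational and $\dim(V_\Pi\cap V_{\Pi'})\le1$, then $\partial\Pi\cap\partial\Pi'=\emptyset$.
\end{lemma}

\begin{proof}
By the classification of arithmetic lattices (see \cite{BBKS}), $\G$ is commensurable with the unit group of an anisotropic form. This is either a quadratic form over a totally real field $k$ or a skew-Hermitian form over a quaternion algebra over $k$. Say that a subspace of $\R^{n,1}$ is \emph{defined over $k$} if it comes from a subspace or submodule of the space carrying the form. Such $2$-dimensional subspaces are dense.

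If $V_\Pi$ is defined over $k$, the unit group of the restricted form is cocompact, so $\Pi$ is rational. Conversely, if $\Pi$ is rational, then $V_\Pi$ is the sum of the images of $g-1$ as $g$ runs over any finite-index subgroup of $\G_\Pi$, so it is defined over $k$. Sums and intersections of subspaces defined over $k$ are defined over $k$, and by anisotropy a null line is not. The three assertions follow.
\end{proof}

For each rational line $\ell$ fix a non-trivial translation $c_\ell\in\G_\ell$. It preserves every $3$-plane containing $\ell$.

\subsection{Labelled graphs}

Identify $\G$ with a free orbit in $\HH^n$, and choose $D\ge1$ so that every point is within $D$ of $\G$. The finite set $S=\{g: d(1,g)\le 10D\}$ contains $1$ and generates $\G$.

A \emph{labelled graph} has an element of $S$ on each oriented edge, with inverse labels on opposite edges. Maps of labelled graphs preserve labels, but may collapse edges labelled $1$. A path $p$ has a label $\lab(p)\in\G$. Two paths are \emph{equivalent} if they have the same ends and the same label. The labels of the loops at a vertex $y$ of $Y$ form a subgroup $\G(Y,y)$ of $\G$.

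To \emph{join} two vertices is to connect them by a new edge labelled $1$. To join along a map is to join each vertex to its image. If $Y$ is connected and $p,p'$ are paths from $y$ to $x,x'$, then joining or identifying $x$ and $x'$ enlarges $\G(Y,y)$ by the single generator
\begin{equation}\label{join}
\lab(p)\,\lab(p')^{-1}.
\end{equation}

For $\Pi\subset\HH^n$, let $[\Pi]$ be the graph whose vertices are the elements of $\G$ within $D$ of $\Pi$, with an edge labelled $g^{-1}g'$ from $g$ to $g'\neq g$ whenever $g^{-1}g'\in S$. It is connected if $\Pi$ is, and it is uniformly quasi-isometric to $\Pi$ if $\Pi$ is convex.

\subsection{Rooms}

A \emph{colour} is a rational line passing within $D$ of $1$. Consider an edge $e$ with label $s$ whose initial and final vertices have colours $\ell$ and $\ell'$, where $\ell$ and $s\ell'$ are skew. Let $\Pi=\Pi_e$ be the span of $\ell$ and $s\ell'$, and put $c=c_\ell$ and $c'=sc_{\ell'}s^{-1}$.

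\begin{definition}\label{room}
An \emph{$R$-room} for $e$ with \emph{periods} $(p,p')$ is a graph $K\backslash[\Pi]$, where $K$ is finitely generated and is the kernel of a homomorphism $\phi:G\to\Z$. Here $G$ has finite index in $\G_\Pi$, and we require that $\phi(c^p)=\phi(c'^{p'})=1$ and that
\begin{enumerate}
\item[(i)] every non-trivial element of $G$ moves every point of $\Pi$ by more than $R$;
\item[(ii)] the lines $\ell$ and $s\ell'$ lie in different $G$-orbits and have stabilisers $\langle c^p\rangle$ and $\langle c'^{p'}\rangle$, and two distinct lines in these orbits are more than $R$ apart unless they form a $G$-translate of $\{\ell,s\ell'\}$.
\end{enumerate}
The images of $[\ell]$ and $s[\ell']$ are the two \emph{sides} of the room.
\end{definition}

\begin{lemma}\label{rooms}
There is a dense open set $U\subset(0,\infty)$, depending on $(\ell,s,\ell')$, such that if $p'/p\in U$ and $R>0$, then there is an $R$-room with periods $(jp,jp')$ for all sufficiently divisible $j$.
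\end{lemma}

\begin{proof}
The uniform lattice $\G_\Pi<\Isom(\HH^3)$ is virtually compact special \cite{Ag2}. So it has a torsion-free, orientation-preserving subgroup of finite index which is RFRS \cite{Ag1}, and whose quasiconvex subgroups are separable virtual retracts \cite{HW}. Suitable powers of $c$ and $c'$ freely generate a quasiconvex subgroup. Hence there is an RFRS subgroup $G_0$ of finite index whose rational cohomology classes take arbitrary values on these two powers.

By \cite[Theorem 5.1]{Ag1}, each non-zero rational class lies in the closure of a fibred cone after restriction to some subgroup $G_1$ of finite index. Fibred cones are open, and evaluation on powers of $c$ and $c'$ is a linear surjection onto $\R^2$. So, arbitrarily near any positive number, there is an open interval each of whose rational points $p'/p$ has the following property: some such $G_1$ has a fibred class $\phi$ with $\phi(c^{jp})=\phi(c'^{jp'})\ne0$ whenever these elements lie in $G_1$. Let $U$ be the union of these intervals.

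Given $R$, shrink $G_1$ so that (i) holds. For large, sufficiently divisible $j$, the Schottky group $F=\langle c^{jp},c'^{jp'}\rangle<G_1$ satisfies (ii). The elements of $G_1$ that bring one of $\ell,s\ell'$ within $R$ of one of $\ell,s\ell'$ lie in finitely many double cosets $FgF$. By separability, some subgroup $G\supset F$ of finite index misses all of these except $F$, so $G$ satisfies (ii). Finally replace $G$ by $G\cap\phi^{-1}(\phi(F))$ and rescale $\phi$.
\end{proof}

\subsection{Affine graphs}

An \emph{affine graph} is a labelled graph $\Theta$, in which each edge has distinct ends, together with a map $a_e(z)=az+b$ for each oriented edge $e$, where $a\geq1$ and $b$ are integers. An edge is \emph{plain} if both of its maps are the identity. The \emph{unfolding} $\Theta^\sharp$ has a vertex $(v,z)$ for each vertex $v$ and each $z\in\Z$. For each edge $e$ from $v$ to $w$ and each $z$, it has an edge with the same label from $(v,a_e(z))$ to $(w,a_{\bar e}(z))$. If all edges are plain then $\Theta^\sharp=\Theta\times\Z$.

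Suppose that each vertex $v$ has a colour $\ell_v$, and that the two lines of every edge are skew. Write $c_v=c_{\ell_v}$. We obtain a \emph{scaffold} $\Sc(\Theta)$ from $\Theta^\sharp$ as follows.
\begin{itemize}
\item For each vertex $v$, choose $p_v\geq 1$ so that $c_v^{p_v}$ has translation length greater than $R$. Add a copy of $[\ell_v]$, called the \emph{rail} of $v$, and join each $(v,z)$ to its vertex $c_v^{p_vz}$.
\item For each edge $e$ from $v$ to $w$, with $a_e(z)=az+b$ and $a_{\bar e}(z)=a'z+b'$, add an $R$-room with periods $(ap_v,a'p_w)$. Join its sides to the rails of $v$ and $w$ along the maps $g\mapsto c_v^{bp_v}g$ and $sg\mapsto c_w^{b'p_w}g$.
\end{itemize}
If $\Theta$ is finite then scaffolds exist for every $R$. Indeed, by Lemma~\ref{rooms} each edge imposes only a dense open condition on the ratios of the $p_v$.

\begin{lemma}\label{fg}
If $\Theta$ is finite and connected, the group of $\Sc(\Theta)$ is finitely generated.
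\end{lemma}

\begin{proof}
In the notation of Definition~\ref{room} we have $Kc^{pz}s=Ks\,c_{\ell'}^{p'z}$. Hence every edge of $\Theta^\sharp$ is equivalent to a path through two rails and a room. After discarding $\Theta^\sharp$ we are left with finitely many rails and rooms, joined along connected subgraphs. A rail has trivial group, and a room has the finitely generated group $K$.
\end{proof}

Let $Q$ be a finite group. A \emph{cocycle} on a labelled graph $Y$ is a multiplicative function $\omega$ from paths to $Q$ that is constant on equivalence classes. If $Y$ is connected, every homomorphism $\G(Y,y)\to Q$ is given by a cocycle: choose a path from $y$ to each vertex.

For an edge $e$ from $(v,z)$ to $(w,z)$, let $\omega_e(z)$ be the value of $\omega$ on the path that goes from $(v,0)$ to $(v,z)$ along the rail of $v$, crosses $e$, and returns to $(w,0)$ along the rail of $w$.

\begin{lemma}\label{periodic}
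If $e$ is a plain edge of $\Theta$ and $\omega$ is a cocycle on $\Sc(\Theta)$, then $\omega_e(z)$ is a periodic function of $z$.
\end{lemma}

\begin{proof}
The loops at $(v,0)$ that run through the room of $e$ give a homomorphism $K\to Q$. It sends $c^{pz}c'^{-p'z}$ to $\omega_e(z)\omega_e(0)^{-1}$. Since $K$ is finitely generated, the kernel contains a characteristic subgroup $K_0$ of finite index. The group $G/K_0$ is finite-by-$\Z$, and $c^p$ and $c'^{p'}$ have the same image in $\Z$. So $c^{pm}=c'^{p'm}$ in $G/K_0$ for some $m\geq1$, and $m$ is a period.
\end{proof}

\section{General position}

We now show how to choose colours so that adding a scaffold creates no short elements.

\subsection{Models}

A \emph{model} is a connected labelled graph $M$ in which every loop has label $1$. It has a developing map to $\G$, unique up to translation, through which we define $d$ and Gromov products on its vertices. We say that $M$ is
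\begin{itemize}
\item \emph{$\lambda$-tight} if any vertices $x,y$ are connected by a path of length at most $\lambda(d(x,y)+1)$;
\item \emph{$A$-thin} if its image is $A$-quasiconvex and, for each vertex $x$ and each $t\geq0$, at most $A(1+t)^Ae^{2t}$ vertices $y$ have $d(x,y)\le t$.
\end{itemize}
Thin subsets of $\G$ are defined in the same way. Both properties persist, with new constants, if a graph is joined to $M$ along a map of bounded multiplicity. We use this without further comment.

Our graphs will depend on $R$. Such a family $Y$ is \emph{locally modelled} on a class $\M$ if, for each $r$ and all large $R$, every $r$-ball in $Y$ is isomorphic to an $r$-ball in a member of $\M$.

\begin{lemma}\label{global}
Suppose that $Y$ is locally modelled on $\lambda$-tight models, and let $L>0$. For large $R$, every non-trivial label of a loop in $Y$ has translation length greater than $L$.
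\end{lemma}

\begin{proof}
Fix a large $r$. Let $\gamma$ be a shortest loop in $Y$ whose label is conjugate to the given one. It lies in no $r$-ball, so it is longer than $r$. Each subpath of length at most $r$ of the periodic path $\gamma^\infty$ is shortest in its equivalence class, and so is a geodesic in a model. Thus $\gamma^\infty$ develops to an $r$-local quasigeodesic whose constants depend only on $\lambda$ and $D$. For large $r$ it is therefore a global quasigeodesic, with constants independent of $r$ \cite[Chapter 3]{CDP}. So its label has translation length at least a fixed multiple of $r$.
\end{proof}

A \emph{book} is a model consisting of a rail $[\ell]$ joined to finitely many \emph{pages} $[\Pi]$, where each $\Pi$ is a $3$-plane containing $\ell$. Books with a bounded number of pages are uniformly thin. For points $p,p'$ at distances $r,r'$ from $\ell$, whose projections to $\ell$ are $t$ apart, we have
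\[
\cosh d(p,p')=\cosh r\cosh r'\cosh t-\sinh r\sinh r'\cos\theta,
\]
where $\theta$ is the angle between their components in $V_\ell^\perp$. If $p\in\Pi$, $p'\in\Pi'$ and $V_\Pi\cap V_{\Pi'}=V_\ell$, then $\theta$ is bounded away from $0$, so
\begin{equation}\label{book}
d(p,p')\geq r+t+r'-C(\Pi,\Pi').
\end{equation}
Hence books whose pages come from a finite list, and meet pairwise in this way, are uniformly tight.

A \emph{piece} is a copy of $[\Pi]$ for a line or $3$-plane $\Pi$, or a quasigeodesic ray with fixed constants. A \emph{$(B,C)$-decoration} of $M$ is a model $M'$ obtained by attaching pieces to $M$ and to each other, such that each vertex $p$ of a piece has a \emph{foot} $x\in M$, at graph distance at most $4$ from that piece, with the following properties.
\begin{enumerate}
\item[(D1)] $(p|q)_x\le B$ for all $q\in M$.
\item[(D2)] If $p,p'$ have feet $x,x'$ with $d(x,x')\le 2B+\delta$, then $p$ and $p'$ are connected by a path of length at most $C(d(p,p')+1)$.
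\end{enumerate}

\begin{lemma}\label{decorate}
If $M$ is $\lambda$-tight, then $M'$ is tight with a constant depending only on $\lambda,B,C$. If $M$ is $A$-thin, each piece has a single foot, and each vertex is the foot of at most $N$ pieces, then $M'$ is thin with a constant depending only on $A,B,N$.
\end{lemma}

\begin{proof}
By (D1), $d(p,q)\ge d(p,x)+d(x,q)-2B$ for $q\in M$. Suppose that $d(x,x')>2B+\delta$. Then $(x'|p')_x=d(x,x')-(x|p')_{x'}>B+\delta$, while $(p|x')_x\le B$. So $(p|p')_x\le B+\delta$, and
\[
d(p,p')\ge d(p,x)+d(x,x')+d(x',p')-4B-2\delta .
\]
These inequalities and (D2) give tightness.

Under the second set of hypotheses, the image of $M'$ is quasiconvex, since the pieces are uniformly quasiconvex and come close to $M$. For $q\in M$, a piece whose foot is at distance $t'$ from $q$ has $O(e^{2(t-t')})$ vertices within $t$ of $q$. Summing over feet gives $O((1+t)^{A+1}e^{2t})$ vertices in all. The count about a vertex $p$ of a piece reduces, by the two inequalities, to the count about its foot. The only exceptions are the boundedly many pieces with feet within $2B+\delta$ of the foot of $p$, and these contribute $O(e^{2t})$.
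\end{proof}

\subsection{Palettes}

Let $\mathcal W_A$ be the set of $A$-thin subsets of $\G$ containing $1$. It is compact in the product topology. For $W\subset\G$ and $\Pi\subset\HH^n$ put
\[
\ov(\Pi,W)=\sup\{(p|q)_1: p\in\Pi,\ q\in W\}.
\]
When $\Pi$ is a ray, line or $3$-plane, this is finite exactly when $\partial\Pi$ misses the limit set of $W$.

For $W\in\mathcal W_A$ it is controlled by a bounded part of $W$. Put $\kappa=A+\delta+1$, and let $W^t$ be the part of $W$ within $t$ of $1$. Then
\begin{equation}\label{local}
\ov(\Pi,W^{B+2\kappa})\le B\quad\Longrightarrow\quad \ov(\Pi,W)\le B+\kappa .
\end{equation}
Indeed, if $(p|q)_1>B+\kappa$, take $q'\in W$ within $A$ of the point of $[1,q]$ at distance $B+\kappa$ from $1$; then $(p|q')_1\geq B+1$. In particular, if $\ov(\Pi,W)$ is finite, then $\ov$ is bounded on a neighbourhood of $(\Pi,W)$.

\begin{lemma}\label{palette}
Fix $A$ and $N$. For all sufficiently large $B_0$ there is $B_1$ such that, for every $N'$, there is a finite set of colours (a \emph{palette}) with the following property. Suppose that we are given
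\begin{itemize}
\item at most $N$ sets $W\in\mathcal W_A$;
\item at most $N$ triples $(s,\ell',W')$, where $s\in S$, the line $\ell'$ passes within $D$ of $1$, $W'\in\mathcal W_A$, and $\ov(\ell',W')\le B_0+\kappa$;
\item at most $N'$ linear subspaces $V\subset\R^{n,1}$.
\end{itemize}
Then the palette contains a colour $\ell$ such that $\ov(\ell,W)\le B_0$ for each $W$; for each triple, $\ell'$ and $s\ell$ are skew and their span $\Pi$ has $\ov(\Pi,W')\le B_1$; and $\dim(V+V_\ell)=\min\{\dim V+2,n+1\}$ for each $V$.
\end{lemma}

\begin{proof}
By quasiconvexity and the growth bound, the limit set of a thin set has Hausdorff dimension at most $2$. So, for any family of sets $W$, some line passing at distance less than $D$ from $1$ has its ends outside their limit sets. By compactness there is $B_0$ such that every family has a non-empty open set $O$ of lines with $\ov(\ell,W)\le B_0$, valid for all nearby families as well.

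Now consider a triple. The limit set of $W'$ misses $\partial\ell'$. Let $\nu$ be the smooth projection from $\partial\HH^n\smallsetminus\partial\ell'$ to the unit sphere $S^{n-2}$ of $V_{\ell'}^\perp$. The $3$-planes containing $\ell'$ correspond to great circles in $S^{n-2}$, and the boundary of such a plane is the union of $\partial\ell'$ and the preimage of its circle. Since $2+1<n-2$, almost every great circle misses the image under $\nu$ of the limit set of $W'$. So for almost every $\ell\in O$ the required lines are skew and all the numbers $\ov(\Pi,W')$ are finite.

The triples also range over a compact space. Hence there is $B_1$ such that the first two conclusions hold on a non-empty open set of lines, locally uniformly in the data. The third conclusion is open and dense. So some rational line satisfies all three, for the given data and for all nearby data. A last application of compactness gives the palette.
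\end{proof}

\subsection{Good colourings}\label{s:good}

Let $\M$ be a class of $A$-thin, $\lambda$-tight models, and fix $N$. Apply Lemma~\ref{palette} with $N^2$ in place of $N$. Choose
\[
B\geq\max\{B_0,B_1\}+\kappa+11D,\qquad \rho\geq 2B+\delta+20D,\qquad r_0\geq\lambda(\rho+2\kappa+1).
\]
A \emph{scene} is a map $\iota:\Sigma\to Y$ of labelled graphs, at most $N$-to-one on vertices, where $\Sigma$ has valence at most $N$ and some of its vertices are coloured. We require the $2r_0$-ball about each $\iota(v)$ to be a ball in a member of $\M$.

Let $W_v$ be the set of labels of the paths of length at most $r_0$ from $\iota(v)$. Call $w$ \emph{near} $v$ if such a path ends at $\iota(w)$ and its label $g$ has $d(1,g)\le\rho$. In that case the line of $w$, seen from $v$, is $g\ell_w$. The scene is \emph{good} if the following hold for its coloured vertices.
\begin{enumerate}
\item[(G1)] $\ov(\ell_v,W_v)\le B_0$ for each $v$.
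\item[(G2)] Each edge $e$ with coloured ends has an end $w$ such that $\ov(\Pi_e,W_w)\le B_1$, where $\Pi_e$ is seen from $w$.
\item[(G3)] The lines of any $k\le4$ pairwise near vertices span a linear subspace of dimension $\min\{2k,n+1\}$.
\end{enumerate}
These conditions are inherited by any part of a scene.

Now suppose that $\Theta$ is a coloured affine graph without multiple edges, and that $\Theta^\sharp$ is mapped into a graph $Y$ locally modelled on $\M$. We call the colouring \emph{good in $Y$} if the coloured picture within distance $2r_0$ of each vertex of $\Theta^\sharp$ is part of a good scene. If an edge of $\Theta$ at $v$ has no lift at $(v,z)$, we require the scene to contain a copy of that edge too, because its room is still present there.

\begin{proposition}\label{good}
There is a palette, depending on $A,N,B_0,\rho$ but not on $\lambda$, $r_0$ or $R$, with the following properties.
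\begin{enumerate}
\item[{\rm (a)}] If an uncoloured vertex occurs once in each of at most $N$ good scenes, it can be coloured from the palette so that they all remain good.
\item[{\rm (b)}] If a colouring of $\Theta$ from the palette is good in $Y$, then the graph obtained by adding the rails and rooms of $\Sc(\Theta)$ to $Y$ is locally modelled on a class of uniformly thin, uniformly tight models. The thinness constant does not depend on $\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
By thinness, the number of vertices near a given one is bounded in terms of $A,N,\rho$. This bounds the number $N'$ of subspaces spanned by the lines of at most three of them. Take the palette for this $N'$. By (G1) and (\ref{local}), each coloured neighbour gives an admissible triple. So (a) follows from Lemma~\ref{palette}.

For (b), conditions (i) and (ii) of Definition~\ref{room} show that a ball in the rails and rooms far from $\Theta^\sharp$ is a ball in a book. These books are uniformly tight by (G3) and (\ref{book}).

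Any other ball lies in a larger ball centred in $Y$. Take a model $M$ for $Y$ there. Attach a rail at each vertex of $\Theta^\sharp$ in the ball, and attach the graphs $[\Pi_e]$ along these rails. By (i) and (ii), the result is a model for our ball when $R$ is large. We claim that it is a decoration of $M$, the foot of a piece being a vertex at which it is attached.

Condition (D1) follows from (G1), (G2) and (\ref{local}). For (D2), two pieces with feet within $2B+\delta$ of each other are in one of finitely many relative positions. If they have a rail in common, use (G3) and (\ref{book}). If not, their boundaries are disjoint, by (G3) and Lemma~\ref{rational}. Then every geodesic between them passes near the feet, which are boundedly far apart in $M$. This proves the claim, and Lemma~\ref{decorate} completes the proof.
\end{proof}

\section{Forcing homomorphisms to extend}\label{s:force}

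In this section and the next we suppress the choice of colours, which is made in Section 6.

\begin{lemma}\label{complex}
Let $\Delta$ be a finite, connected, simplicial labelled graph of valence at most $N$. There is a finite labelled $2$-complex $\K$, containing $\Delta=\Delta\times\{0\}\subset\Delta\times[0,1]$, such that
\begin{enumerate}
\item[{\rm (a)}] labels induce an isomorphism $\pi_1\K\to\G$;
\item[{\rm (b)}] the valence of $\K$ is bounded in terms of $N$ and $|S|$, and each edge has distinct ends;
\item[{\rm (c)}] the $1$-skeleton of each cell is a model with at most four edges, and each cell meeting $\Delta$ lies in $\Delta\times[0,1]$.
\end{enumerate}
Here the vertical edges of products are labelled $1$.
\end{lemma}

\begin{proof}
Form $\Delta'$ by attaching a loop of three edges labelled $s,1,1$ to a base vertex of $\Delta$, for each $s\in S$. The kernel of the surjection $\pi_1\Delta'\to\G$ is normally generated by finitely many loops $\gamma$. Start with $\Delta\times[0,1]\cup\Delta'\times[1,m]$ for large $m$. We attach a disc for each $\gamma$, using disjoint ranges of levels above $1$.

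Develop $\gamma$ to a piecewise geodesic loop in $\HH^n$. Fill it by a map of a square that is constant on the three sides other than the bottom, and subdivide the square into a fine grid. To a bottom vertex assign the nearest end of the geodesic segment containing its image. To a vertex on the other three sides assign $1$, and to an interior vertex assign a nearest point of $\G$. Adjacent vertices receive elements within $10D$ of each other, so the grid is labelled. Its bottom reads $\gamma$, with pauses before and after each step.

Attach the bottom along $\gamma$, climbing one level at each pause. Attach the other three sides along the vertical line over the base vertex, going up and then down, and collapsing one edge if parity requires it. Each vertex is visited a bounded number of times, and (a)--(c) follow.
\end{proof}

Let $X$ be a connected labelled graph, and suppose that $\Delta\subset X$ is a subgraph as above with $\G(\Delta,x)=\G(X,x)$ for $x\in\Delta$. We construct a connected graph $E(X)\supset X$ in four steps. All affine graphs here are plain.

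\begin{enumerate}
\item[(E1)] Let $\Delta^+$ be the union of $\Delta$ and all the vertices of $\K$. Take $\Sc(\Delta^+)$, and for each $z\in\Z$ join $\Delta\times\{z\}$ to a copy $X_z$ of $X$. Put $X_0=X$.
\item[(E2)] Let $\tau_1,\tau_2,\dots$ run periodically through the cells of $\K$. For each $k\ge1$, and each edge of $\tau_k$ not in $\Delta$, say from $v$ to $w$, add a copy of that edge from $(v,k!)$ to $(w,k!)$.
\item[(E3)] For each edge $e$ of $\K$ not in $\Delta$, take a separate scaffold $\Sc(e)$, with the same colours and the same numbers $p_v$ as in (E1).
\item[(E4)] Let $z<z'$ be consecutive levels at which such an edge $e$ was added in (E2). The two copies of $e$, with shortest paths along the two rails, form a loop which we call a \emph{rectangle} of height $z'-z$. Let $P$ be an abstract circuit with the same labels, and take $\Sc(P)$. Join $P\times\{0\}$ to the rectangle. For each $y\ne0$, join $P\times\{y\}$ to an identically labelled rectangle of the same height in $\Sc(e)$. All the rectangles used in $\Sc(e)$ are to occupy disjoint intervals of levels.
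\end{enumerate}

The numbers $p_v$ in (E1) and (E3) are chosen for the whole $1$-skeleton of $\K$. The circuits in (E4) will be coloured from a finite palette. So three suitable values of $p_v$, differing at adjacent vertices, serve for all of them, and only finitely many kinds of room are needed. By Lemma~\ref{complex}(b), the rectangles pass through each vertex a bounded number of times.

\begin{proposition}\label{extend}
Let $\omega$ be a cocycle on $E(X)$ with values in a finite group $Q$, and let $x\in X$. Then the homomorphism $\G(X,x)\to Q$ given by $\omega$ extends to $\G$.
\end{proposition}

\begin{proof}
Changing $x$ conjugates both the subgroup and the homomorphism, so we may take $x\in\Delta$. Let $e$ be an edge of $\K$ not in $\Delta$. By Lemma~\ref{periodic} there is $m$ such that $\omega$ is trivial on every rectangle in $\Sc(e)$ whose height is divisible by $m$.

Consider a rectangle for $e$ in (E4) whose height is divisible by $m$, and let $P$ be its circuit. Then $\omega$ is trivial on $P\times\{y\}$ for every $y\ne0$. Lemma~\ref{periodic}, applied to the edges of $P$, shows that the conjugacy class of $\omega(P\times\{y\})$ is periodic in $y$. So $\omega$ is trivial on $P\times\{0\}$, and hence on the rectangle.

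Now compute the elements $\omega_e(z)$ using the rails of (E1). All but finitely many of the levels $k!$ are divisible by $m$. We have therefore shown that $\omega_e(z)$ takes a constant value $\omega_e(\infty)$ at all sufficiently high levels where $e$ is present. For an edge $e$ of $\Delta$, Lemma~\ref{periodic} gives $\omega_e(k!)=\omega_e(0)$ for large $k$, and we put $\omega_e(\infty)=\omega_e(0)$.

The boundary of each $2$-cell of $\K$ is present at arbitrarily high levels $k!$, and it has label $1$. So the product of the $\omega_e(\infty)$ around it is trivial. Thus $e\mapsto\omega_e(\infty)$ defines a homomorphism from $\pi_1\K=\G$ to $Q$. It agrees with $\omega$ on the loops of $\Delta\times\{0\}$, whose labels form $\G(X,x)$. Conjugating by the value of $\omega$ on the edge joining $x$ to $(x,0)$ gives the required extension.
\end{proof}

\section{Machines that draw graphs}\label{s:machine}

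\subsection{Reversible counter machines}

A \emph{counter machine} has finitely many states and finitely many counters with values in $\N$. An instruction leads from one state to another. It increments or decrements a counter, does nothing, or tests that a counter is zero or that it is positive. The machine is \emph{reversible} if any two instructions leaving the same state, and any two entering the same state, are the two opposite tests of one counter. Such a machine is deterministic, and can be run backwards.

We use Morita's theorem \cite{Mo}: for each partial computable function $F$ there is a reversible counter machine that takes $(x,0,\dots,0)$ in its start state to $(x,F(x),0,\dots,0)$ in its final state whenever $F(x)$ is defined. No instruction enters the start state or leaves the final state.

\begin{lemma}\label{program}
There is a constant $N_0$ with the following property. For any finite sets $\T_1,\dots,\T_5$ there are five reversible machines, each with $N_0$ counters and a start state that no instruction enters. The $i$th machine has an \emph{outlet} state $q_\tau$ for each $\tau\in\T_i$, and a set of \emph{$s$-waiting} states for each $s\in S$.

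Suppose that $f_i^h:\N\to\T_i\times\N$, for $h\in\N$, are injective maps, with $f_i^h(v)$ computable from $(h,i,v)$. Then for some $h$ the five machines, started with counters $(h,0,\dots,0)$, run for ever, and
\begin{enumerate}
\item[{\rm (a)}] they are in outlets at the same times $t_0<t_1<\cdots$, and at time $t_v$ the $i$th is in $q_\tau$ with counters $(h,y,0,\dots,0)$, where $(\tau,y)=f_i^h(v)$;
\item[{\rm (b)}] for each $s$ they are in $s$-waiting states at the same times, and these times include arbitrarily long intervals.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the elements of $\T_i$. Let $U(h,x)$ be the output of the program numbered $h$ on the input $(h,x)$. Some program computes $f_i^h(v)$ from the input $(h,i,0,v)$, and computes $v$ from $(h,i,1,f_i^h(v))$. We take $h$ to be its number.

Apply Morita's theorem to $U$ twice, running the second machine backwards to erase $v$. This gives a reversible machine, independent of the $f_i^h$, that replaces $(h,v)$ by $(h,y,\tau)$. Then count $\tau$ down to zero along a chain of states, so as to finish in a state depending on $\tau$, with counters $(h,y,0,\dots,0)$. Call this machine $A_i$, and let $T_i(v)$ be its running time. Its number of counters does not depend on $\T_i$.

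Let $A_i'$ run $A_j$ forwards and then backwards for each $j\ne i$, and finally run $A_i$ at half speed. (To halve the speed, split each state into two, connected by an idle instruction.) The running time of $A_i'$ is $2\sum_jT_j(v)$ plus a constant, and so is independent of $i$. Its final states are the outlets.

The $i$th machine works in rounds. A round begins with one stage for each $s\in S$, which moves $v$ to an empty counter and back; its states are the $s$-waiting states. The round then runs $A_i'$, runs a new copy of $A_i'$ backwards, and increments $v$. It is entered from the start state by the test $v=0$, and from the previous round by the test $v>0$. These machines are reversible and satisfy (a) and (b).
\end{proof}

\subsection{From machines to affine graphs}\label{s:theta}

Fix words $\alpha,\sigma,u$ in $S$ representing hyperbolic elements with six distinct fixed points $\alpha^\pm,\sigma^\pm,u^\pm$, such that $su^+\ne u^-$ for all $s\in S$. Put $\beta_s=u^Rsu^R$. Since $\beta_s\beta_1^{-1}=u^Rsu^{-R}$, the elements $\beta_s$ generate $\G$.

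Represent the counters by the exponents of the first $N_0$ primes in an integer. Increments and decrements become $z\mapsto pz$ and $pz\mapsto z$, and tests become restrictions to residue classes modulo $p$. So each instruction is a union of boundedly many partial maps $az+b\mapsto a'z+b'$. By reversibility, every pair consisting of a state and an arbitrary integer has at most one successor and at most one predecessor.

We turn the $i$th machine into a finite affine graph $\Theta_i$, starting with its states as vertices. Edges are plain unless we say otherwise.
\begin{itemize}
\item Each partial map $az+b\mapsto a'z+b'$ from $q$ to $q'$ gives a path labelled $\alpha^R$ from $q$ to $q'$. Its first edge carries $az+b$ at $q$, and its last edge carries $a'z+b'$ at $q'$.
\item At each $s$-waiting state there is a loop labelled $\beta_s$.
\item At each outlet there is a path, called a \emph{stalk}, whose label begins with $\sigma^{2R}$. Its far end is a \emph{terminal}. Certain disjoint pairs of terminals are connected by edges, called \emph{chords}. We identify $\T_i$ with the set of stalks.
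\item There are three more vertices $w_0,w_1,w_2$, with edges $w_0w_1$ and $w_1w_2$ labelled $1$, and a \emph{start path} labelled $\alpha^R$ from $w_2$ to the start state. We count $w_2$ as a terminal. In $\Theta_1$ it has a chord labelled $1$ to the terminal of one stalk, the \emph{root stalk}.
\end{itemize}
We keep only the component containing the start state. The valence of $\Theta_i$ is at most a constant $N_1$, independent of $R$ and of the stalks.

Now let $Z'$ be a connected infinite labelled graph with a root of valence $1$. Suppose that its edges are divided into five classes, that edges of one class are disjoint, and that the edge at the root has class $1$ and label $1$. Number the other vertices by $\N$. Number the edges by $\N$, giving the number $0$ to the edge at the root.

A \emph{plan} for $Z'$ assigns to each non-root vertex $v$ five identically labelled stalks $\tau_i(v)\in\T_i$, subject to the following conditions. If $vv'$ is an edge of class $i$, then $\tau_i(v)$ and $\tau_i(v')$ are connected by a chord with the same label, where $w_2$ stands for the root. If $v$ meets no edge of class $i$, then $\tau_i(v)$ has no chord.

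\begin{proposition}\label{draw}
Suppose that a graph $Z'_h$ and a plan for it are given for each $h\in\N$, computably in $h$. Then for some $h$ the following hold.
\begin{enumerate}
\item[{\rm (a)}] With its chords deleted, the component of $(w_2,2^h)$ in $\Theta_i^\sharp$ is a connected rooted labelled graph $C$ that does not depend on $i$.
\item[{\rm (b)}] When the five copies of $C$ are identified, their terminals and chords form a copy of $Z'_h$ rooted at $(w_2,2^h)$.
\item[{\rm (c)}] The group of $C$ maps onto every finite quotient of $\G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $f_i^h(v)=(\tau_i(v),y)$, where $y$ is the number of the edge of class $i$ at $v$ if there is one, and $y=v$ otherwise. These maps are injective. Take $h$ from Lemma~\ref{program}.

The run of the $i$th machine is a ray in $\Theta_i^\sharp$ labelled $\alpha^R\alpha^R\cdots$. It is embedded, because the machine is reversible and nothing enters the start state. The ray carries a loop $\beta_s$ at each $s$-waiting time and a stalk at each time $t_v$, and these are the same for all $i$. The stalk at time $t_v$ lies at level $2^h3^y$. So its chord, if it has one, leads to the terminal representing the other end of the edge numbered $y$. This proves (a) and (b).

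The group of $C$ contains $\alpha^{Rt}\beta_s\alpha^{-Rt}$ for all $t$ in arbitrarily long intervals. Its image in a finite quotient therefore contains the image of every $\beta_s$, which proves (c).
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{pair}}

\subsection{The subgroup}\label{s:subgroup}

Let $X_i=\Sc(\Theta_i)$. A room of $X_i$ approximates a $3$-manifold $K\backslash\Pi$. Call a vertex of a side \emph{marked} if the corresponding rail vertex is joined to $\Theta_i^\sharp$. Remove from $K\backslash\Pi$ the points within $R/10$ of the marked vertices, and keep the vertices of the room within $D$ of what remains. These vertices, taken over all rooms, together with the rail vertices joined to them, span the \emph{thick part} of $X_i$.

For large $R$ the removed set lifts to a union of disjoint topological balls in $\Pi$, so its complement in $\Pi$ is connected. Thus the thick part of a room is connected and carries all of $K$. Each rail also has a vertex adjacent to the thick parts of all its rooms. It follows that
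\begin{equation}\label{thick}
\text{every path in $X_i$ with thick ends is equivalent to a path in the thick part.}
\end{equation}
By Lemma~\ref{fg}, the thick part contains a finite connected subgraph $\Delta_i$ carrying the group of $X_i$. Use it to form $E(X_i)$.

For $h\in\N$, let $Y_1$ be the union of the five graphs $E(X_i)$, with the five paths $(w_0,2^h),(w_1,2^h),(w_2,2^h)$ identified. Its \emph{root} is $o=(w_2,2^h)$. The $i$th \emph{passage} runs from $o$ to $(w_0,2^h)$, and then along a fixed geodesic ray in the rail of $w_0$ in $X_i$ until it reaches the thick part.

Let $Z\subset Y_1$ be the graph obtained by replacing every copy of every $X_i$ by its thick part, and adding the five passages. It is connected, and (\ref{thick}) gives
\[
\G(Z,o)=\G(Y_1,o).
\]
Expand each vertex of $Z$ into a path labelled by $1$'s, so as to obtain a graph of valence at most $3$. Attach a new root over $o$ by an edge labelled $1$, and divide the edges greedily into five classes. Call the result $Z'_h$. It maps onto $Z$ with bounded multiplicity and has the same group.

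In Section~\ref{s:choices} we shall give these graphs computable plans. Granting this, take $h$ from Proposition~\ref{draw}. Let $Y$ be obtained from $Y_1$ by identifying the five copies of $C$, and joining each terminal of $C$ other than $o$ to the vertex of $Z$ that it represents. Put
\[
\Lambda=\G(Y,o),\qquad \Lambda_i=\G(X_i,o).
\]

\begin{proposition}\label{iso}
The group $\Lambda$ is finitely generated, and $\wh\Lambda\to\wh\G$ is an isomorphism.
\end{proposition}

\begin{proof}
We use (\ref{join}). Corresponding vertices of the copies of $C$ are reached from $o$ by identically labelled paths, so identifying them adds no generator. A terminal and the vertex of $Z$ that it represents are also reached by identically labelled paths, one along chords and one in $Z$. Hence $\Lambda=\G(Y_1,o)=\G(Z,o)$.

For the same reason, the union of the $X_i$ along $C$ has group $\langle\Lambda_1,\dots,\Lambda_5\rangle$. This union contains a copy of $Z'_h$ rooted at $o$, so its group contains $\G(Z,o)$. Therefore $\Lambda=\langle\Lambda_1,\dots,\Lambda_5\rangle$, which is finitely generated by Lemma~\ref{fg}.

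Let $\pi:\Lambda\to Q$ be a homomorphism to a finite group. It is given by a cocycle on $Y$. By Proposition~\ref{extend}, its restriction to $\Lambda_i$ extends to a homomorphism $\pi_i:\G\to Q$. The $\pi_i$ agree on the group of $C$, so they are equal by Proposition~\ref{draw}(c). Thus $\pi$ extends to $\G$, and the extension is unique for the same reason. So restriction is a bijection ${\rm Hom}(\G,Q)\to{\rm Hom}(\Lambda,Q)$ for every finite $Q$, as required.
\end{proof}

\subsection{The choice of colours and stalks}\label{s:choices}

\begin{proposition}\label{choices}
For all large $R$, the colours, stalks and computable plans can be chosen so that the resulting family $Y$ is locally modelled on uniformly tight models.
\end{proposition}

\begin{proof}
The construction refers to itself, so the order of choices matters. We first choose all the palettes, using thinness constants only. The palettes then determine the tightness constants and the radii $r_0$. After that we choose $R$ and build the graphs. The number $h$ comes last.

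\medskip\noindent{\bf Step 1: palettes for $E(X_i)$.}
Whatever colours are used in $\Theta_i$, the graph $X_i$ is locally modelled, along its thick part, on books with at most $N_1$ pages. These are uniformly thin, and the valence of $\Delta_i$ is bounded. The $1$-skeleta of cells are uniformly thin too. Proposition~\ref{good} gives a palette for the complexes $\K$, and a uniformly thin class of models for the graph produced by (E1)--(E3). A second application gives a palette for the circuits in (E4). It also gives a uniformly thin class $\M_1$ of models for $Y_1$ along $Z$, away from the root.

\medskip\noindent{\bf Step 2: the root.}
Choose colours $\ell_0^i,\ell_1^i,\ell_2^i$ for $w_0,w_1,w_2\in\Theta_i$. Let $I_i$ be the span of $\ell_0^i,\ell_1^i$, and let $J_i$ be the span of $\ell_1^i,\ell_2^i$. We require that the fifteen lines satisfy the dimension condition in (G3), and that no $\partial I_i$ or $\partial J_i$ contains $\alpha^+$. The \emph{root model} consists of the path $w_0w_1w_2$, the ray $\alpha\alpha\cdots$, and the five graphs $[I_i]$ with their two rails. It is thin. It is also tight, since the boundaries of the ray and the five planes are pairwise disjoint.

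\medskip\noindent{\bf Step 3: the stalks.}
Read from its terminal, a stalk will be an initial segment of a ray whose label ends with $\sigma^{-1}\sigma^{-1}\cdots$. Every point of the dense set $\G\sigma^-\subset\partial\HH^n$ is the end of such a ray from $1$, with uniform quasigeodesic constants. (Follow the geodesic until it is close to the appropriate translate of the axis of $\sigma$.) The first and last paragraphs of the proof of Lemma~\ref{palette} now give a constant $B'$ and, for each $N'$, a finite set of these rays with the following property. Given a thin set $W$ and $N'$ boundary points, one of the rays ends at none of those points and has $\ov(\,\cdot\,,W)\le B'$.

So we can attach rays greedily at the non-root vertices of $Z'_h$, with two requirements. Each ray has bounded overlap with the local model, and near the root with the planes $J_i$ as well. Rays with near feet have distinct ends. By (\ref{local}) these are local requirements, and by Lemma~\ref{decorate} the resulting decorations are uniformly thin.

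Let $\M_2$ consist of these decorations of $\M_1$ and of the root model, together with the following finitely many tight models:
\begin{itemize}
\item one of our rays, or two of them with distinct ends connected by an edge;
\item the \emph{star} formed by the five periodic rays from $1$ to $\alpha^\pm,u^\pm,\sigma^+$, and its substars;
\item the lines labelled $\cdots\alpha\alpha\cdots$, $\cdots\sigma\sigma\cdots$ and $\cdots uu\,s\,uu\cdots$;
\item the part of the root model belonging to a single $i$, with or without the ray of the root stalk.
\end{itemize}
A state vertex of $\Theta_i^\sharp$ has at most one incoming and one outgoing path labelled $\alpha^R$. Hence $\M_2$ describes $Y$ near all five unfoldings, before their rails and rooms are added. The rooms $I_i$ and their rails are already included.

\medskip\noindent{\bf Step 4: the palette for the machines.}
We apply Proposition~\ref{good} to $\M_2$. One adjustment is needed, because the rail $\ell_1^i$ of the room $J_i$ is already part of the model. For $p\in[J_i]$, take as its foot a nearest vertex $x$ of that rail. We claim that
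\[
d(p,q)\ge d(p,x)+d(x,q)-O(1)
\]
for every vertex $q$ of a decorated root model. For $q\in[I_i]$ this is (\ref{book}). For other $q$ in the root model, the geodesic $[p,q]$ passes near the root, because the relevant boundaries are disjoint. If $q$ lies on a ray with foot $x'$, then $[p,q]$ passes near $x'$ by Step 3, and we apply the previous cases to $x'$.

So (D1) holds for $J_i$ if $B$ is large. Taking $p\in\ell_2^i$ shows that $w_2$ satisfies (G1) if $B_0$ is large. The passages, the start ray, the stalks and the other lines $\ell_1^j$ all diverge uniformly from $\ell_1^i$. Thus any foot of another piece within $2B+\delta$ of $\ell_1^i$ is boundedly close to the root, and we take $\rho$ large enough that the vertices of that piece are near the root. We let $w_1$ take part in (G3) only, and exempt the edge $w_1w_2$ from (G2). Then (D2) holds for $J_i$ exactly as for the other pieces, and the proof of Proposition~\ref{good} is otherwise unchanged.

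\medskip\noindent{\bf Step 5: tightness.}
All palettes are now fixed. The books in Step 1 that actually occur have their pages in a finite list and satisfy (G3), so they are uniformly tight. Lemma~\ref{decorate} and Proposition~\ref{good} now give tightness constants for each successive class of models. Fix $r_0$ large enough for all of them, and let $R$ be large.

\medskip\noindent{\bf Step 6: colouring $\Theta_i$.}
Let $\Omega_i$ consist of a base vertex, $2N_1$ loops labelled $\alpha^R$, the loops $\beta_s$, and a path labelled $\sigma^R$. We colour the disjoint union of the $\Omega_i$ so that the following scenes are good. In one scene, the $R/3$-neighbourhoods of the five base vertices are mapped to the star. In each of the others, the interiors of all the loops or paths with a given label are laid along the corresponding line. Every vertex lies in at most two scenes, so Proposition~\ref{good}(a) applies.

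Map the states of $\Theta_i$, the paths between them, the loops $\beta_s$, the last half of the start path, and the initial segment $\sigma^R$ of each stalk to $\Omega_i$. There are enough loops $\alpha^R$ to make this map injective on the edges at each state. Pull back the colours, and call these vertices \emph{standard}.

Next choose the rays at the vertices of $Z'_h$ within $R/20$ of the root, measured along the passages. Then colour the rest of the five start paths and of the root stalk, using Proposition~\ref{good}(a). These choices involve only the root model and the passages, so they depend neither on the rest of $\Theta_i$ nor on $h$.

Cut each ray from Step 3 so that it ends with $\sigma^{-2R}$; this gives finitely many stalk labels. Consider a single stalk with such a label, or two whose rays have distinct ends, connected by a chord. Include in $\Theta_i$ one copy of this configuration for every colouring that is standard where required and is good when the configuration is mapped to its rays. There are finitely many of these. Together with the root stalk they define $\T_i$, and hence $\Theta_i$ and $X_i$.

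\medskip\noindent{\bf Step 7: colouring $E(X_i)$.}
Colour $\K$ so that the projection $\Delta_i\times[0,1]\to X_i$, and the identity map of each cell, are good scenes on $1$-skeleta. Then colour the circuits in (E4). Each lies in two scenes: one contains all the rectangles of (E1) and (E2), and the other consists of a single rectangle in $\Sc(e)$. One such rectangle suffices because all its translates have isomorphic neighbourhoods. In both cases Proposition~\ref{good}(a) applies.

\medskip\noindent{\bf Step 8: the plans.}
The graphs $Z'_h$ are now defined. Continue the greedy choice of rays over all their vertices. Take five copies of each resulting stalk, and connect the $i$th copies by the edges of class $i$. With the start paths, these form a single scene in $Y_1$ with the stalks attached, where at the root we use the root model. Its standard vertices are far from $Z$, and the colours chosen so far are good. Colour the remaining vertices greedily.

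Every part of a good scene is good. So each resulting coloured stalk, or pair of stalks with a chord, is one of those included in $\Theta_i$. This is a plan for $Z'_h$.

The plan is computable. The graphs are built from finitely many periodic rails and rooms, by the explicit rules (E1)--(E4). Each greedy choice depends only on a ball of bounded radius and on the earlier choices in it, so it can be read from a finite table. The parameter $h$ enters only through the level $2^h$ of the root. Thus Proposition~\ref{draw} applies, and $Y$ is defined.

Finally, each colouring is good in the graph to which its scaffold is added. For $E(X_i)$ this is Step 7. For the $\Theta_i$ it follows from Step 8 near $Z$, and from Step 6 everywhere else. In particular, the star scene accounts for the edges at a state that do not lift to a given level. By Proposition~\ref{good}(b) and Steps 4 and 5, the graph $Y$ is locally modelled on a uniformly tight class that does not depend on $R$.
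\end{proof}

\subsection{Conclusion}

\begin{proof}[{\bf Proof of Theorem~\ref{pair}}]
Take $Y$ as in Proposition~\ref{choices}, with $R$ large. Proposition~\ref{iso} gives finite generation and (a), and Lemma~\ref{global} gives (b).
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
The subgroups $\Lambda_L$ of Theorem~\ref{pair} are finitely generated and residually finite, and $\C(\Lambda_L)=\C(\G)$. Suppose that they are isomorphic to a single group $\Lambda$ for arbitrarily large $L$. We then obtain faithful representations $\rho_L:\Lambda\to{\rm O}(n+1,\mathbb C)$.

By Grothendieck's theorem \cite{Gr}, restriction is an equivalence from the category of finite-dimensional complex representations of $\G$ to that of $\Lambda_L$. Hence
\[
H^1(\Lambda_L;\mathfrak{so}(n+1,\mathbb C))\cong H^1(\G;\mathfrak{so}(n+1,\mathbb C)),
\]
and the latter vanishes by the Calabi--Weil theorem. By Weil's criterion, the conjugacy class of $\rho_L$ is open in the affine variety ${\rm Hom}(\Lambda,{\rm O}(n+1,\mathbb C))$. (For both facts see \cite[Chapters VI and VII]{Ra}.)

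There are only finitely many open conjugacy classes. So for a fixed $g\ne1$ in $\Lambda$, the spectral radius of $\rho_L(g)$ takes finitely many values. But its logarithm is the translation length of $\rho_L(g)$, which is at least $L$. This is a contradiction.
\end{proof}

The proof uses uniformity to work with a finite set of labels. It uses $n\geq6$ in Lemma~\ref{palette}, and again when passing from (G3) to disjoint boundaries. It gives no information about finite presentations, and it leaves the following open.

\begin{question}
Does Theorem~\ref{pair} hold for every lattice in $\Isom(\HH^n)$ with $n\ge4$? Are the lattices of Theorem~\ref{main} determined by their finite quotients among finitely presented, residually finite groups?
\end{question}

\end{document}
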